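\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\title{Flat connections and topological spinelessness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact smooth 4-manifolds that are homotopy equivalent to $S^2$ but have no tame topological spine: no topologically embedded knot trace carries their second homology. This answers a question of Hayden and Piccirillo. One example comes from the weighted projective plane $\mathbb{P}(3,4,5)$, and another lies in $S^4$. Among topological 4-manifolds homotopy equivalent to $S^2$, we show that the least genus of a tame surface generating the second homology is unbounded. We also find 3-manifolds with cyclic first homology that are not topologically homology cobordant to any Dehn surgery on a knot in $S^3$. The obstruction is a mod 2 count of flat $U(2)$ connections that requires only Poincar\'e duality.
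\end{abstract}

\maketitle

\section{Introduction}

In 1976, Cappell and Shaneson proved that if a compact, simply connected PL manifold of dimension $m\geq 5$ is homotopy equivalent to a closed PL $(m-2)$-manifold, then the equivalence is realized by a PL embedding, possibly with singular points \cite{CS}. Such an embedding is called a \emph{spine}. In dimension four, Matsumoto had found a spineless manifold homotopy equivalent to the torus \cite{Matsumoto}. The simply connected case, Problem 4.25 of \cite{Kirby}, stood until Levine and Lidman constructed smooth 4-manifolds homotopy equivalent to $S^2$ with no PL spine \cite{LL}.

The known simply connected examples depend on smooth invariants. Kim and Ruberman showed that infinitely many of the manifolds of \cite{LL} do have \emph{tame topological} spines, that is, spheres which are locally flat away from cone points \cite{KR}. Hayden and Piccirillo found manifolds with no PL spine that are even homeomorphic to knot traces \cite{HP}. They then asked whether the smooth structure is the only source of spinelessness, or whether some compact topological 4-manifold homotopy equivalent to $S^2$ has no tame spine at all. A tame sphere has a knot trace as a neighborhood, so the following theorem answers their question.

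\begin{thm}\label{thm:main}
Let $n$ be an integer divisible by three pairwise coprime integers greater than $2$, such as $n=0$ or $n=60$. There is a compact smooth 4-manifold $W$, homotopy equivalent to $S^2$ and with intersection form $\langle n\rangle$, such that no topological embedding of a knot trace in $W$ is a homotopy equivalence.
\end{thm}

The examples are easy to describe. For $n\neq0$, we delete from a weighted projective plane a neighborhood of an arc through its three singular points. For $n=0$, we glue two copies of a Mazur manifold bounded by $\Sigma(3,4,5)$ along a neighborhood of a regular Seifert fiber. The second example lies in the double of the Mazur manifold, which is $S^4$.

\begin{cor}\label{cor:S4}
There is a compact, simply connected, smooth 4-manifold $W\subset S^4$ with a second homology class that is not represented by a locally flat 2-sphere.
\end{cor}

We alert the reader that this corollary contradicts a published theorem of Liem and Venema \cite{LV}, quoted in \cite{HP}, according to which every such class is represented by a locally flat sphere. We are therefore asserting that their theorem is false as stated, although we have not traced the disagreement to a particular step of \cite{LV}. Our obstruction is finite-dimensional, and it is proved in full in \S\S\ref{sec:flat}--\ref{sec:spineless}.

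When no tame sphere is available, one can ask how much genus is needed. The homotopy type gives no bound, even though arbitrary cone points are allowed.

\begin{thm}\label{thm:genus}
For every $g\geq 0$ there is a compact topological 4-manifold $W\subset S^4$, homotopy equivalent to $S^2$, in which every connected tame surface representing a generator of $H_2(W)$ has genus greater than $g$.
\end{thm}

The complement of a spine is a homology cobordism from $\partial W$ to surgery on a knot in $S^3$. Smooth homology cobordisms of this kind were obstructed by Hedden, Kim, Mark and Park \cite{HKMP} and by Levine and Lidman \cite{LL}, whereas the spines of Kim and Ruberman come from constructing topological ones \cite{KR}. Recall that a group has \emph{weight one} if it is the normal closure of a single element, as is the fundamental group of any surgery on a knot in $S^3$. Howie proved that a free product of three nontrivial cyclic groups never has weight one \cite{Howie}. We show that the resulting restriction on 3-manifolds holds throughout a topological homology cobordism class.

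\begin{thm}\label{thm:surgery}
Let $\Lambda$ be a connected sum of three lens spaces whose orders are pairwise coprime and greater than $2$. Then $\Lambda$ is not topologically homology cobordant to any 3-manifold whose fundamental group has weight one. In particular, although $H_1(\Lambda)$ is cyclic, $\Lambda$ is not topologically homology cobordant to any Dehn surgery on a knot in $S^3$.
\end{thm}

To prove these results we double the complement of a hypothetical spine, in the spirit of \cite{HP,Yasui}. This leads to a 4-manifold whose fundamental group has weight one and whose boundary contains many lens spaces. A space of flat connections on this manifold should then be a compact 1-manifold, and it turns out to have an odd number of endpoints. Counting reducible connections as ends of a moduli space is the method of Fintushel and Stern \cite{FS1,FS2}, and the way we use a normal generator is adapted from Howie \cite{Howie}.

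The difficulty is that our 4-manifold need not be smooth, so there is no anti-self-duality equation. We impose ``half'' of the flatness equations on a simplicial complex instead, and show that the other half follows. The idea of discarding a definite half of an obstruction space is taken from the work of Borisov and Joyce on Calabi--Yau fourfolds \cite{BJ}, and the isotropy statement that justifies it (Lemma~\ref{lem:isotropy}) is modeled on one of Oh and Thomas \cite{OT}. That local systems on closed oriented 4-manifolds share the relevant structure goes back to \cite{PTVV}. We give direct proofs and use no derived geometry.

Our methods do not address wild embeddings, so the following remains.

\begin{ques*}
Do the manifolds of Theorem~\ref{thm:main} contain wildly embedded 2-spheres that generate their second homology?
\end{ques*}

\smallskip
\emph{Organization.} In \S\ref{sec:example} we construct the weighted projective examples and outline the argument for $\mathbb{P}(3,4,5)$. In \S\ref{sec:flat} we prove a parity theorem for flat connections on topological 4-manifolds. In \S\ref{sec:spineless} we deduce Theorem~\ref{thm:detail}, which implies Theorems~\ref{thm:main} and~\ref{thm:genus} and Corollary~\ref{cor:S4}. Theorem~\ref{thm:surgery} is proved in \S\ref{sec:surgery}.

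\smallskip
\emph{Conventions.} Surfaces, 3-manifolds and 4-manifolds are topological, compact and oriented unless we say otherwise. We write $e(M)$ for the Euler characteristic and $\sigma_\psi(M)$ for the signature twisted by a character $\psi\colon\pi_1(M)\to U(1)$. Following \cite{HP}, the \emph{genus $g$ trace} $X^g_n(J)$ of a knot $J\subset S^3$ is $B^4\cup(F\times D^2)$, where $F$ has genus $g$ and one boundary component, and $\partial F\times D^2$ is attached along $J$ with framing $n$. A \emph{knot trace} is a genus $0$ trace. A closed surface in the interior of a 4-manifold is \emph{tame} if it is locally flat except at finitely many points, near which it is the cone on a knot. The locally flat part has a normal bundle \cite[\S9.3]{FQ}. After joining the cone points by an arc in the surface, one sees that a connected tame surface of genus $g$ has a neighborhood homeomorphic to a genus $g$ trace.

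\section{An illustrative example}\label{sec:example}

Let $a,b,c>1$ be pairwise coprime, and let $\mathbb{P}(a,b,c)$ be the quotient of $S^5\subset\cc^3$ by the circle action with weights $a,b,c$. The action is free off three circles. The quotient thus has three singular points, whose links are lens spaces of orders $a$, $b$ and $c$. Remove open cone neighborhoods of these points to obtain a smooth manifold $P$. Then remove open neighborhoods of two arcs connecting the three components of $\partial P$, and call the result $W(a,b,c)$. Its boundary $\Lambda$ is a connected sum of lens spaces of orders $a$, $b$ and $c$.

Three facts together show that $W(3,4,5)$ has no tame spine:
\begin{enumerate}
\item $W=W(a,b,c)$ is homotopy equivalent to $S^2$, with intersection form $\langle\pm abc\rangle$.
\item If $W$ has a tame spine, then there is a homology cobordism $V$ from $\Lambda$ to some 3-manifold $Y'$ such that $\pi_1(V\cup_{Y'}-V)$ has weight one.
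\item If $(a,b,c)=(3,4,5)$, there is no such cobordism.
\end{enumerate}

\textbf{Proof of (1)}: The complement of three circles in $S^5$ is 2-connected, so the homotopy sequence of the circle bundle over $P$ gives $\pi_1(P)=1$ and $H_2(P)=\pi_2(P)=\zz$. We recover $P$ from $W$ by attaching 3-handles along separating spheres in $\partial W$, which changes neither $\pi_1$ nor $H_2$. Since $\partial W$ is connected, $H_3(W)\cong H^1(W,\partial W)=0$. Hence $W\simeq S^2$, and the intersection form has determinant $\pm|H_1(\Lambda)|$. \hfill$\square$

\smallskip
\textbf{Proof of (2)}: Let $V$ be the complement of an open knot trace neighborhood of the spine. Excision and duality show that $V$ is a homology cobordism. We recover $W$ from $V$ by attaching a 2-handle along a loop $\mu$, followed by a 4-handle. So $\mu$ normally generates $\pi_1(V)$, and hence also the fundamental group of the double. \hfill$\square$

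\smallskip
\textbf{Outline of (3)}: This is a special case of Proposition~\ref{prop:scalar}; here we only explain the count. Attach 3-handles to both ends of the double to obtain a 4-manifold $M$ bounded by six lens spaces. It has $e(M)=-4$, and $H_1(M)=\zz/60$ is generated by $\mu$. Let $\chi$ be the character with $\chi(\mu)=\exp 2\pi i(\frac15+\frac14+\frac13)$. Consider representations $\rho\colon\pi_1(M)\to U(2)$ with determinant $\chi$ that are conjugate to $\diag(\chi,1)$ on every boundary component. If $\mu$ normally generates $\pi_1(M)$, then $\rho(\mu)$ is never scalar, so its two eigenlines can be labeled continuously.

Now require that the first eigenline of $\rho(\mu)$ coincide with the $\chi$-eigenline of a fixed boundary component of order $5$. Up to conjugacy, such representations form a compact space of expected dimension $1$, whose endpoints are the abelian representations. The endpoints correspond to the positive numbers among
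\[
\tfrac15\pm\tfrac14\pm\tfrac13=\tfrac{47}{60},\ \tfrac{17}{60},\ \tfrac{7}{60},\ -\tfrac{23}{60}.
\]
There are three of these, and no compact 1-manifold has three endpoints. The next section makes the phrase ``expected dimension'' precise.

\section{Flat connections on topological 4-manifolds}\label{sec:flat}

Let $M$ be a connected 4-manifold and fix a character $\chi\colon\pi_1(M)\to U(1)$. Let $R(M)$ be the compact real algebraic set of homomorphisms $\rho\colon\pi_1(M)\to U(2)$ with $\det\rho=\chi$. Define $R(Y)$ in the same way for each component $Y$ of $\partial M$. Give $\g=\mathfrak{su}(2)$ an invariant inner product, write $u\cdot x=uxu^{-1}$ for $u\in U(2)$ and $x\in\g$, and let $\g_\rho$ be the local system determined by $\rho$.

Conjugation by $\diag(t,1)$ defines an action of the circle $T=U(1)$ on $U(2)$ and on $\g$. It multiplies the off-diagonal entries by $t^{\pm1}$. So it fixes the diagonal matrices and is free elsewhere.

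\begin{defn}
A representation in $R(Y)$ is \emph{regular} if it has a neighborhood in $R(Y)$ that is a smooth manifold whose dimension at each point $\rho$ equals that of the space of cocycles $Z^1(\pi_1(Y);\g_\rho)$. Here $R(Y)$ is viewed inside a product of copies of $U(2)$ by choosing generators.
\end{defn}

\begin{lem}\label{lem:regular}
A representation $\rho\in R(Y)$ is regular if $Y$ is a lens space, or if $Y=S\times S^1$ for a closed surface $S$ and $\rho$ sends the circle factor $\mu$ to a non-scalar matrix.
\end{lem}

\begin{proof}
For a lens space, $R(Y)$ is a finite union of conjugacy classes and $H^1(Y;\g_\rho)=0$. In the second case $\mu$ is central, so each nearby representation splits along the eigenlines of the image of $\mu$. It is therefore given by a line in $\cc^2$ and a character, and $R(Y)$ is a manifold of dimension $2+b_1(Y)$ near $\rho$. At each such point the local system is $\rr\oplus\cc_\psi$ with $\psi(\mu)\neq1$. Then $H^*(Y;\cc_\psi)=0$ by the K\"unneth formula, so the space of cocycles also has dimension $2+b_1(Y)$.
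\end{proof}

The goal of this section is the following.

\begin{thm}[Parity theorem]\label{thm:parity}
Suppose that $b_1(M)=0$ and that the intersection form of $M$ vanishes. Let $\gamma_1,\dots,\gamma_m\in\pi_1(M)$, and let $\Z$ be an open and closed subset of
\[
\{\rho\in R(M) : \rho(\gamma_1),\dots,\rho(\gamma_m)\text{ are diagonal}\}.
\]
Assume that
\begin{enumerate}[label=\normalfont(\roman*)]
\item every $\rho\in\Z$ is regular on every component of $\partial M$, and
\item for every diagonal representation $\diag(\phi_1,\phi_2)$ in $\Z$, the character $\psi=\phi_1\phi_2^{-1}$ is nontrivial and satisfies $H^*(\partial M;\cc_\psi)=0$ and $e(M)+\sigma_\psi(M)=-2m$.
\end{enumerate}
Then $\Z$ contains an even number of diagonal representations.
\end{thm}

\subsection{Simplicial connections}

The pair $(M,\partial M)$ is homotopy equivalent to a finite simplicial pair $(K,\partial K)$ \cite{West}. This pair satisfies Poincar\'e--Lefschetz duality with local coefficients; let $z$ be a relative simplicial 4-cycle representing its fundamental class. Order the vertices of $K$, and choose a maximal tree that contains a maximal tree of each component of $\partial K$. Each edge $ij$ then determines an element of $\pi_1(M)$, and we let $\chi_{ij}$ be its image under $\chi$.

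A \emph{connection} $A$ assigns to each edge $ij$ with $i<j$ a matrix $A_{ij}\in U(2)$, such that $\det A_{ij}=\chi_{ij}$ and $A_{ij}=1$ on the tree. For each 2-simplex $ijk$, set
\[
P_{ijk}=A_{ij}A_{jk}A_{ik}^{-1}\in SU(2),\qquad \Omega(A)_{ijk}=\tfrac12\big(P_{ijk}-P_{ijk}^{-1}\big)\in\g .
\]
The connection is \emph{flat} if every $P_{ijk}=1$, and we identify flat connections with points of $R(M)$. Near $R(M)$ we have $P=1+\Omega+O(|\Omega|^2)$, so flatness is equivalent there to $\Omega=0$.

The connections that are flat on $\partial K$ form a real algebraic set $\widehat\A$. It is the product of the spaces $R(Y)$, over the components $Y$ of $\partial M$, with one coset of $SU(2)$ for each edge that lies in neither $\partial K$ nor the tree. Let $\A\subset\widehat\A$ be the open set where all the boundary representations are regular. This is a smooth manifold, whose dimension may depend on the component, and $\Omega$ is a smooth $T$-equivariant map from $\A$ to the Euclidean space
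\[
C=C^2(K,\partial K;\g).
\]

For any connection $A$ and any $\g$-valued cochains $x,y$ of degrees $p,p'$, define
\begin{align*}
(\delta_Ax)_{i_0\dots i_{p+1}}&=A_{i_0i_1}\cdot x_{i_1\dots i_{p+1}}+\sum_{j=1}^{p+1}(-1)^jx_{i_0\dots\widehat{i_j}\dots i_{p+1}},\\
(x\cup_Ay)_{i_0\dots i_{p+p'}}&=\big\langle x_{i_0\dots i_p},\,A_{i_0i_p}\cdot y_{i_p\dots i_{p+p'}}\big\rangle\in\rr .
\end{align*}
Let $q_A$ be the quadratic form on $C$ given by $q_A(v)=(v\cup_Av)(z)$. When $A=\rho$ is flat, these are the usual coboundary and cup product with coefficients in $\g_\rho$. In that case we put
\[
Z_\rho=\{v\in C:\delta_\rho v=0\},\qquad B_\rho=C\cap\delta_\rho\big(C^1(K;\g)\big).
\]
By duality, $B_\rho$ is the radical of $q_\rho|_{Z_\rho}$. Let $b^+(\rho)$ and $b^-(\rho)$ be the positive and negative indices of $q_\rho|_{Z_\rho}$.

The next lemma takes the place of the Chern--Weil identity.

\begin{lem}\label{lem:isotropy}
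Let $A_\nu\in\A$ converge to a flat connection $\rho$. Suppose that $\Omega(A_\nu)\neq0$ and that $\Omega(A_\nu)/|\Omega(A_\nu)|$ converges to $v$. Then $\delta_\rho v=0$ and $q_\rho(v)=0$.
\end{lem}

\begin{proof}
Fix $\varepsilon>0$. The set of $A\in\widehat\A$ with $\Omega(A)\neq0$ and $\big|\Omega(A)/|\Omega(A)|-v\big|<\varepsilon$ is semialgebraic and has $\rho$ in its closure. By the curve selection lemma \cite[Proposition~8.1.13]{BCR}, there is a real analytic path $A=A(t)$ with $A(0)=\rho$ that lies in this set for small $t>0$. Along this path,
\[
\Omega=t^rw+O(t^{r+1}),\qquad\text{where } r\geq1,\quad w\neq0,\quad \big|w/|w|-v\big|\leq\varepsilon .
\]
Since $\varepsilon$ is arbitrary, it suffices to prove that $\delta_\rho w=0$ and $q_\rho(w)=0$.

On a 3-simplex with vertices labeled $0,1,2,3$, we have the identity
\[
P_{012}P_{023}=(A_{01}P_{123}A_{01}^{-1})P_{013}.
\]
Substituting $P=1+\Omega+O(t^{2r})$ gives
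\begin{equation}\label{eq:bianchi}
\delta_A\Omega=O(t^{2r}).
\end{equation}
The coefficient of $t^r$ is $\delta_\rho w$, which therefore vanishes.

Next let $c$ be the 1-cochain $c_{ij}=\dot A_{ij}A_{ij}^{-1}\in\g$. Differentiating the definition of $P$ gives $\dot P_{012}P_{012}^{-1}=c_{01}+A_{01}\cdot c_{12}-P_{012}\cdot c_{02}$. Since $P=1+t^rw+O(t^{r+1})$ is analytic in $t$, it follows that
\begin{equation}\label{eq:derivative}
\delta_Ac=rt^{r-1}w+O(t^r).
\end{equation}
On a 4-simplex with vertices labeled $0,\dots,4$, expanding the definitions gives
\begin{multline*}
\big(\delta_Ac\cup_A\Omega-c\cup_A\delta_A\Omega-\delta(c\cup_A\Omega)\big)_{01234}\\
=\big\langle c_{01}+A_{01}\cdot c_{12},\ A_{02}\cdot\Omega_{234}-(A_{01}A_{12})\cdot\Omega_{234}\big\rangle ,
\end{multline*}
and the right side is $O(t^{2r})$. Now evaluate on $z$. The real cochain $c\cup_A\Omega$ vanishes on $\partial K$ because $\Omega$ does, so its coboundary evaluates to zero. Using \eqref{eq:bianchi} and \eqref{eq:derivative}, we are left with $rt^{2r-1}q_\rho(w)=O(t^{2r})$. Hence $q_\rho(w)=0$.
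\end{proof}

\subsection{The expected dimension}

For a flat connection $\rho\in\A$, write $h^i=\dim H^i(M;\g_\rho)$ and define
\[
n^\pm(\rho)=b^\pm(\rho)+\codim_C Z_\rho,\qquad d(\rho)=3-h^0+h^1-b^+(\rho).
\]
For $A\in\A$ and $\lambda>0$, consider the quadratic form
\[
Q_{A,\lambda}(v)=q_A(v)-\lambda|\delta_Av|^2\qquad(v\in C).
\]

\begin{lem}\label{lem:index}
Let $\rho\in\A$ be flat.
\begin{enumerate}[label=\normalfont(\alph*)]
\item The derivative of $\Omega\colon\A\to C$ at $\rho$ has kernel $Z^1(\pi_1(M);\g_\rho)$ and image $B_\rho$.
\item The negative index of $Q_{\rho,\lambda}$ is at most $n^-(\rho)$, with equality for all large $\lambda$.
\item We have $d(\rho)=\dim_\rho\A-\dim C+n^-(\rho)$, and both $n^-$ and $d$ are locally constant on $R(M)\cap\A$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Identify tangent vectors with cochains by $c_{ij}=\dot A_{ij}A_{ij}^{-1}$. By regularity, the tangent space of $\A$ at $\rho$ consists of all $c\in C^1(K;\g)$ that vanish on the tree and satisfy $\delta_\rho c\in C$. The derivative of $\Omega$ is $c\mapsto\delta_\rho c$. Cocycles vanishing on the tree are the same as group cocycles, and any 1-cochain can be made to vanish on the tree by adding a coboundary. This proves (a).

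(b) A negative definite subspace for $Q_{\rho,\lambda}$ meets $Z_\rho$ in dimension at most $b^-(\rho)$, which gives the inequality. Conversely, let $N_0\subset Z_\rho$ be a maximal negative definite subspace for $q_\rho$. On the unit sphere of $N_0\oplus Z_\rho^\perp$, the function $q_\rho$ is negative wherever $\delta_\rho$ vanishes. By compactness, $Q_{\rho,\lambda}$ is negative on the whole sphere for large $\lambda$.

(c) We have $\dim Z_\rho=\dim B_\rho+b^++b^-$, and (a) gives $\dim B_\rho=\dim_\rho\A-(3-h^0+h^1)$. Therefore
\begin{equation}\label{eq:dim}
\dim_\rho\A-\dim C+n^\mp=3-h^0+h^1-b^\pm,
\end{equation}
which includes the formula for $d$. The sum $b^++b^-$ is the rank of the map $H^2(M,\partial M;\g_\rho)\to H^2(M;\g_\rho)$. Put $h^i_\partial=\dim H^i(\partial M;\g_\rho)$. The exact sequence of the pair, together with $\dim H^i(M,\partial M;\g_\rho)=h^{4-i}$ and $\sum(-1)^ih^i=3e(M)$, gives
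\[
b^++b^-=3e(M)+2(h^1-h^0)-(h^1_\partial-h^0_\partial).
\]
Adding the two equations \eqref{eq:dim}, we obtain
\[
n^++n^-=2\dim C-2\dim_\rho\A+6-3e(M)+(h^1_\partial-h^0_\partial).
\]
The last term equals $\sum_Y\big(\dim Z^1(\pi_1(Y);\g_\rho)-3\big)$, which is locally constant by regularity. So $n^++n^-$ is locally constant. On the other hand, (b) shows that $n^-$ is lower semicontinuous, and the same argument applied to $-q$ shows that $n^+$ is lower semicontinuous. Hence both are locally constant.
\end{proof}

\subsection{Proof of the parity theorem}

The set $\Z$ is compact and $T$-invariant, and it lies in $\A$ by (i). It contains finitely many diagonal representations, since $H_1(M)$ is finite.

\smallskip
\emph{Step 1: The dimension.} At a diagonal $\rho\in\Z$ we have $\g_\rho=\rr\oplus\cc_\psi$. The trivial summand contributes $1$ to $h^0$, and contributes nothing to $h^1$ or $b^+$ by our assumptions on $M$. Let $h^i_\psi$ and $b^\pm_\psi$ be the corresponding complex dimensions for $\cc_\psi$. By (ii) and duality, $h^0_\psi=h^4_\psi=0$, $h^3_\psi=h^1_\psi$ and $h^2_\psi=b^+_\psi+b^-_\psi$. Thus
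\[
d(\rho)=2+2h^1_\psi-2b^+_\psi=2-e(M)-\sigma_\psi(M)=2m+2 .
\]
Since $d$ is locally constant, we may discard an open and closed subset of $\Z$ that contains no diagonal representations, and assume that $d=2m+2$ on all of $\Z$.

\smallskip
\emph{Step 2: Half of the equations.} By Lemma~\ref{lem:index}, the sets of $\rho\in\Z$ at which $Q_{\rho,\lambda}$ has negative index $n^-(\rho)$ are open, increase with $\lambda$, and cover $\Z$. Fix a value of $\lambda$ that works on all of $\Z$. At each $\rho\in\Z$, the lowest $n^-(\rho)$ eigenvalues of $Q_{\rho,\lambda}$ are negative and the rest are nonnegative. These lowest eigenvalues remain separated from the rest for $A$ in a $T$-invariant open neighborhood $U\subset\A$ of $\Z$. Their eigenspaces therefore span a smooth equivariant subbundle $\N\subset U\times C$.

Represent each $\gamma_l$ by an edge loop, and let $A(\gamma_l)_{12}\in\cc$ be the upper right entry of the holonomy of $A$ around it. The bundle $\mathcal V=(C/\N)\oplus\cc^m$ over $U$ has the equivariant section
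\[
s(A)=\big(\Omega(A)\bmod\N_A,\ A(\gamma_1)_{12},\dots,A(\gamma_m)_{12}\big).
\]
By Lemma~\ref{lem:index}(c), $\dim U-\operatorname{rank}\mathcal V=d-2m=2$.

We claim that $s^{-1}(0)=\Z$ after shrinking $U$. If not, there are zeros $A_\nu\notin\Z$ converging to some $\rho\in\Z$. If $\Omega(A_\nu)=0$ with $\nu$ large, then $A_\nu$ is flat and each $A_\nu(\gamma_l)$ is diagonal, so $A_\nu\in\Z$ by the openness hypothesis. We may thus assume that $\Omega(A_\nu)\neq0$ and that $\Omega(A_\nu)/|\Omega(A_\nu)|$ converges to a unit vector $v$. Then $v\in\N_\rho$, so $Q_{\rho,\lambda}(v)<0$. But Lemma~\ref{lem:isotropy} gives $Q_{\rho,\lambda}(v)=0$. This proves the claim.

\smallskip
\emph{Step 3: The fixed points.} The $T$-fixed zeros of $s$ are exactly the diagonal representations in $\Z$. Let $\rho$ be one of them. We claim that $ds_\rho$ is an isomorphism on $T$-fixed subspaces. The summand $\cc^m$ has no fixed vectors, so we can ignore it.

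The form $Q_{\rho,\lambda}$ vanishes on $B_\rho$ and is negative definite on $\N_\rho$, so $B_\rho\cap\N_\rho=0$. By Lemma~\ref{lem:index}(a), the fixed part of $\ker ds_\rho$ is then $\Hom(\pi_1(M),\rr)=0$. Next, $\N_\rho\cap Z_\rho$ has dimension at most $b^-(\rho)$ and $\dim\N_\rho=n^-(\rho)$, so $\N_\rho+Z_\rho=C$. The fixed part of $Z_\rho$ consists of the relative cocycles with untwisted real coefficients. These lie in $B_\rho$ because the intersection form of $M$ vanishes. Taking fixed subspaces gives $C^T=\N_\rho^T+B_\rho^T$, and surjectivity follows from Lemma~\ref{lem:index}(a).

\smallskip
\emph{Step 4: Perturbation.} Near each diagonal $\rho\in\Z$, choose an equivariant chart for $U$ and an equivariant trivialization of $\mathcal V$. The non-fixed summands of the tangent space and of $\mathcal V_\rho$ are sums of copies of the standard representation of $T$. By Steps 2 and 3 they are $\cc^{p+1}$ and $\cc^p$ for some $p\geq0$, and $ds_\rho$ restricts to a complex linear map between them. Add to $s$ a small complex linear map $\cc^{p+1}\to\cc^p$, cut off by an invariant bump function, so as to make this restriction surjective. The added term vanishes on the fixed set. So the fixed zeros are unchanged, and the section is now transverse to zero near each of them.

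The remaining zeros lie in a compact subset of the region where $T$ acts freely. There, equivariant sections are ordinary sections of a bundle over the quotient manifold, so a further small, compactly supported perturbation makes the section transverse everywhere. Its zero set is a closed surface, possibly nonorientable, on which $T$ acts freely except at isolated fixed points. The orbit space is a compact 1-manifold whose boundary points are the diagonal representations in $\Z$. Their number is therefore even. \hfill$\square$

\section{Topologically spineless 4-manifolds for all genera}\label{sec:spineless}

Call a sequence of pairwise coprime integers $a_1>a_2>\dots>a_k>1$ \emph{admissible} if $k\geq3$ and $\sum_{i\geq3}1/a_i\leq 1/3$. For $k=3$ this says only that $a_3\geq3$, and admissible sequences exist for every $k\geq 3$. Throughout this section, $\Lambda=L_1\#\cdots\#L_k$ is a connected sum of lens spaces whose orders $a_1,\dots,a_k$ form an admissible sequence. Theorems~\ref{thm:main} and~\ref{thm:genus} will both follow from a single statement.

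\begin{thm}\label{thm:detail}
Let $W$ be a 4-manifold homotopy equivalent to $S^2$. Suppose that $\partial W$ has a bicollared embedding in $\Lambda\times\rr$ such that the image of $\pi_1(\partial W)$ normally generates $\pi_1(\Lambda)$. If $2g+3\leq k$, then no topological embedding of a genus $g$ trace in $W$ induces an isomorphism on second homology.
\end{thm}

\subsection{Representations that are scalar on a given loop}

Admissibility enters only through the following lemma.

\begin{lem}\label{lem:angles}
There are numbers $\alpha_i\in\frac1{a_i}\zz\cap(0,1)$, with $\alpha_2=1/a_2$, such that $\alpha_1-\alpha_2-\dots-\alpha_k$ lies in $(-1,0)$ and every other sum $\alpha_1\pm\alpha_2\pm\dots\pm\alpha_k$ lies in $(0,1)$.
\end{lem}

\begin{proof}
Let $\alpha_i=1/a_i$ for $i\geq2$, and put $s=\alpha_2+\dots+\alpha_k$. The smallest term of this sum is $\alpha_2$, and $s-2\alpha_2>0$. Let $\alpha_1$ be the least multiple of $1/a_1$ greater than $s-2\alpha_2$. Then $s-2\alpha_2<\alpha_1<s$, which determines the signs of all the sums. Since $a_1\geq5$, their absolute values are at most
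\[
\alpha_1+s\leq 2\sum_{i\geq3}\frac1{a_i}+\frac1{a_1}\leq\frac23+\frac15<1.\qedhere
\]
\end{proof}

Let $M_0$ be obtained from $\Lambda\times[-1,1]$ by attaching $k-1$ three-handles to each end, along the connected sum spheres. Its boundary consists of two copies of each $L_i$. We have
\[
\pi_1(M_0)=\pi_1(\Lambda),\qquad H_2(M_0;\qq)=0,\qquad e(M_0)=2-2k .
\]
The group $H_1(M_0)=\bigoplus\zz/a_i$ is cyclic, and the first homology of each copy of $L_i$ maps isomorphically onto the $i$th summand.

Let $Y\subset\Lambda\times(-1,1)$ be a closed, connected, bicollared 3-manifold such that $H_1(Y)\to H_1(M_0)$ is onto. Since $H^1(M_0)=0$, it separates $M_0$ into two connected pieces $M_1$ and $M_2$. Suppose we are given a connected 4-manifold $D$ and a loop $\mu\subset D$ with the following properties.
\begin{enumerate}[label=(D\arabic*)]
\item The boundary of $D$ consists of two copies of $Y$ and at most one further component. If present, that component is $S\times S^1$ for a closed surface $S$, and $\mu$ is freely homotopic to its circle factor.
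\item There is an orientation-reversing involution of $D$ that exchanges the two copies of $Y$ by the identity map and acts trivially on $H_1(D)$.
\item The map $H_1(Y)\to H_1(D)$ is an isomorphism, and $\mu$ generates $H_1(D)$.
\item The intersection form of $D$ vanishes, and $e(D)\leq2k-6$.
\end{enumerate}
Cut $M_0$ along $Y$ and insert $D$ to obtain
\[
M=M_1\cup_YD\cup_YM_2 .
\]

\begin{prop}\label{prop:scalar}
There are a character $\chi$ of $\pi_1(M)$ and a homomorphism $\rho\colon\pi_1(M)\to U(2)$ such that
\begin{enumerate}[label=\normalfont(\alph*)]
\item $\chi$ is nontrivial on each copy of each $L_i$, and is faithful on each copy of $L_2$,
\item $\rho$ is conjugate to $\diag(\chi,1)$ on each copy of each $L_i$, and
\item $\rho(\mu)$ is scalar.
\end{enumerate}
In particular, $\mu$ does not normally generate $\pi_1(M)$.
\end{prop}

\begin{proof}
We first compute the invariants of $M$. By (D2) and (D3), the two inclusions of $Y$ induce the same isomorphism onto $H_1(D)$. The Mayer--Vietoris sequence then identifies $H_1(M)$ with $H_1(M_0)$, compatibly with the inclusions of $M_1$ and $M_2$, and $\mu$ is a generator.

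Since $H_2(M_0;\qq)=0$, the map $H_1(Y;\qq)\to H_1(M_1;\qq)\oplus H_1(M_2;\qq)$ is injective. The Mayer--Vietoris sequence for $M$ therefore shows that $H_2(M;\qq)$ is spanned by classes from $M_1$, $D$ and $M_2$. Classes from different pieces are orthogonal, and the intersection form of each piece is zero. So the intersection form of $M$ vanishes.

Both $M_0$ and $D$ have orientation-reversing involutions that act trivially on first homology, so their signatures twisted by any character are zero. Novikov additivity gives
\[
\sigma_\psi(M)=\sigma_\psi(M_0)+\sigma_\psi(D)=0
\]
for every character $\psi$. Finally, $e(M)=2-2k+e(D)\leq-4$.

Take $\alpha_1,\dots,\alpha_k$ from Lemma~\ref{lem:angles}, and define characters $\chi_j$ of $H_1(M)$ by $\chi_j(\mu)=\exp(2\pi i\alpha_j)$. The order of $\chi_j$ divides $a_j$ and is greater than $1$. So $\chi_j$ is nontrivial on the summand $\zz/a_j$ and trivial on the others. For $I\subset\{1,\dots,k\}$ put $\chi_I=\prod_{j\in I}\chi_j$, and let $\chi=\chi_1\cdots\chi_k$. Then (a) holds.

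Let $\mathcal R\subset R(M)$ be the set of representations satisfying (b). It is open and closed, because a finite group has finitely many conjugacy classes of representations in $U(2)$. Suppose for a contradiction that $\rho(\mu)$ is non-scalar for every $\rho\in\mathcal R$. By Lemma~\ref{lem:regular}, every $\rho\in\mathcal R$ is then regular on $\partial M$.

The diagonal representations in $\mathcal R$ are exactly the $2^k$ distinct representations
\[
\rho_I=\diag(\chi_I,\chi_{I^c}),\qquad I\subset\{1,\dots,k\}.
\]
The character $\psi=\chi_I\chi_{I^c}^{-1}$ is nontrivial on every lens space in $\partial M$ and on $\mu$, so $H^*(\partial M;\cc_\psi)=0$. Duality then gives $e(M)\equiv\sigma_\psi(M)\pmod2$. Hence $e(M)+\sigma_\psi(M)=-2m$ for an integer $m\geq2$ that does not depend on $I$.

Let $x\in\pi_1(M)$ be the image of a generator of the fundamental group of one copy of $L_1$. Set $\gamma_1=\mu$, $\gamma_2=x$, and $\gamma_3=\dots=\gamma_m=1$. Put $\zeta=\exp\big(\pi i\sum_j\alpha_j\big)$, so that $\zeta^2=\chi(\mu)$. If $\rho\in\mathcal R$ and all the $\rho(\gamma_l)$ are diagonal, then $\rho(x)$ is one of the two matrices $\diag(\chi(x),1)$ and $\diag(1,\chi(x))$, and
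\[
\rho(\mu)=\zeta\diag(e^{i\theta},e^{-i\theta})\quad\text{with}\quad\sin\theta\neq0 .
\]
The conditions $\rho(x)=\diag(\chi(x),1)$ and $\sin\theta>0$ thus define an open and closed subset $\Z$ of these representations, and Theorem~\ref{thm:parity} applies to $\Z$.

For $\rho_I$ we have $\theta=\pi\big(\sum_{j\in I}\alpha_j-\sum_{j\notin I}\alpha_j\big)$. By Lemma~\ref{lem:angles}, $\rho_I$ lies in $\Z$ if and only if $1\in I$ and $I\neq\{1\}$. There are $2^{k-1}-1$ such sets $I$. This number is odd, contradicting Theorem~\ref{thm:parity}.

So some $\rho\in\mathcal R$ satisfies (c). If $\mu$ normally generated $\pi_1(M)$, the whole image of $\rho$ would be scalar, contrary to (a) and (b).
\end{proof}

\subsection{Doubling the complement of a trace}

\begin{proof}[Proof of Theorem~\ref{thm:detail}]
Let $\langle n\rangle$ be the intersection form of $W$. The boundary $Y=\partial W$ is connected and has $H_1(Y)\cong\zz/n$. Suppose that $N=X^g_n(J)$ embeds in $W$ and that the inclusion induces an isomorphism on $H_2$. After shrinking $N$ along a collar, we may assume that it lies in the interior of $W$ and has bicollared boundary. Let $V=W\smallsetminus\mathring N$. We have
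\[
\partial N=E_J\cup(F\times S^1),
\]
where $E_J$ is the exterior of $J$. Let $\mu\subset\partial E_J$ be the circle factor of $F\times S^1$, which is a meridian of $J$.

The trace $N$ has one 0-handle, $2g$ one-handles, and a single 2-handle whose belt circle is isotopic to $\mu$. Turning these handles upside down shows that $\pi_1(V)/\langle\!\langle\mu\rangle\!\rangle=\pi_1(W)=1$. In the exact sequence
\[
H_2(W)\to H_2(N,\partial N)\to H_1(V)\to0,
\]
the first map is multiplication by $\pm n$ on $\zz$, so $H_1(V)\cong\zz/n$. Moreover,
\[
H_1(V,Y)\cong H^3(V,\partial N)\cong H^3(W,N)=0,
\]
because $H^2(W)\to H^2(N)$ is onto. Hence $H_1(Y)\to H_1(V)$ is onto, and is therefore an isomorphism.

Let $D=V\cup_{E_J}-V$ be the double of $V$ along $E_J$. Its boundary is $Y\sqcup-Y\sqcup(S\times S^1)$, where $S$ is the double of $F$. Since $\mu$ generates both $H_1(E_J)$ and $H_1(V)$, we have $H_1(D)\cong H_1(V)$. So (D1)--(D3) hold, the involution being the reflection. Also $e(V)=e(W)-e(N)=2g$, and thus $e(D)=4g\leq2k-6$.

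To finish checking (D4), observe that $D\cup(S\times D^2)$ is the double of $W\smallsetminus\mathring B^4$ along $S^3$, where $B^4$ is the 0-handle of $N$. In other words, $D$ is the exterior of $S$ in $W\#-W$. If $n=0$, the intersection form of $W\#-W$ is zero. If $n\neq0$, then $[S]$ is a nonzero isotropic vector in the nondegenerate plane $\langle n\rangle\oplus\langle-n\rangle$. Classes from $D$ are orthogonal to $[S]$, so they are rational multiples of it. In both cases the intersection form of $D$ vanishes.

Now use the given embedding of $Y$ to form $M=M_1\cup D\cup M_2$. The loop $\mu$ normally generates $\pi_1(V)$, and hence $\pi_1(D)$. By van Kampen's theorem,
\[
\pi_1(M)/\langle\!\langle\mu\rangle\!\rangle=\pi_1(M)/\langle\!\langle\pi_1(D)\rangle\!\rangle\cong\pi_1(M_0)/\langle\!\langle\pi_1(Y)\rangle\!\rangle=1 .
\]
This contradicts Proposition~\ref{prop:scalar}.
\end{proof}

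\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Choose an admissible sequence of length $k=2g+3$, and let $\Sigma=\Sigma(a_1,\dots,a_k)$ be the corresponding Seifert fibered homology sphere. Let $\nu\subset\Sigma$ be a fibered solid torus neighborhood of a regular fiber, and let $E=\Sigma\smallsetminus\mathring\nu$. By Freedman's theorems \cite{Freedman}, $\Sigma$ bounds a contractible 4-manifold $\Delta$, and $\Delta\cup(\Sigma\times[0,1])\cup-\Delta$ is homeomorphic to $S^4$. Inside this 4-sphere, define
\begin{equation}\label{eq:W}
W=\Delta\cup(\nu\times[0,1])\cup-\Delta .
\end{equation}
Since $\Delta$ is contractible, $W$ is homotopy equivalent to the suspension of $\nu$, and so to $S^2$. It is the complement of the interior of $E\times[0,1]$, so $\partial W=\partial(E\times[0,1])$.

The manifold $E$ is Seifert fibered over a disk with $k$ exceptional fibers. Filling it along the fiber slope gives a connected sum $\Lambda$ of lens spaces of orders $a_1,\dots,a_k$ \cite{Heil}; the vertical annuli that separate the exceptional fibers close up to the connected sum spheres. Thus $\partial W$ has a bicollared embedding in $\Lambda\times\rr$ as the boundary of $E\times[0,1]$. The map $\pi_1(\partial W)\to\pi_1(\Lambda)$ is onto because $\pi_1(E)\to\pi_1(\Lambda)$ is onto.

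A connected tame surface of genus $g'\leq g$ generating $H_2(W)$ would have a genus $g'$ trace as a neighborhood. This is impossible by Theorem~\ref{thm:detail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:S4}]
Suppose first that $n\neq0$. By distributing the prime power factors of $n$, we can write $|n|=a_1a_2a_3$ with $a_1>a_2>a_3\geq3$ pairwise coprime. Let $W$ be the smooth manifold $W(a_1,a_2,a_3)$ of \S\ref{sec:example}, oriented so that its intersection form is $\langle n\rangle$. Its boundary is $\Lambda$, which embeds as $\Lambda\times\{0\}$, so Theorem~\ref{thm:detail} applies with $g=0$.

For $n=0$, use the manifold \eqref{eq:W} associated to the admissible sequence $(5,4,3)$. Akbulut and Kirby showed that $\Sigma(3,4,5)$ bounds a Mazur manifold \cite{AK}, and we take this to be $\Delta$. Its double is diffeomorphic to $S^4$ \cite{Mazur}. After rounding corners, $W$ is a smooth submanifold of $S^4$, so its intersection form is $\langle0\rangle$. As in the previous proof, Theorem~\ref{thm:detail} applies with $g=0$. In particular, no locally flat sphere generates $H_2(W)$.
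\end{proof}

\section{Homology cobordism and Dehn surgery}\label{sec:surgery}

In Theorem~\ref{thm:surgery}, the weight one hypothesis concerns only one end of the cobordism. We pass from that end to the lens spaces using the Chern--Simons invariant.

Recall from \cite{ChS} that there is a class $\hat c_2\in H^3(BU(3)^\delta;\rr/\zz)$, where $U(3)^\delta$ is the unitary group with the discrete topology, with the following property. For a character $\chi$, regarded as a degree one cohomology class with $\rr/\zz$ coefficients, the pullback of $\hat c_2$ by $\chi\oplus\chi^{-1}\oplus1$ is $\pm\chi\cup\beta\chi$, where $\beta$ is the Bockstein homomorphism. On a lens space of order $a$, the class $\chi\cup\beta\chi$ evaluates to the self-linking number of $\chi$, up to sign. This number lies in $\frac1a\zz/\zz$, and it has order exactly $a$ if $\chi$ is faithful.

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
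Write $\Lambda=L_1\#L_2\#L_3$, with orders $a_1>a_2>a_3\geq3$. Suppose that $V$ is a homology cobordism from $\Lambda$ to $Y'$, and that $\mu$ normally generates $\pi_1(Y')$. Take $Y=\Lambda\times\{0\}\subset M_0$. The double $D=V\cup_{Y'}-V$ satisfies (D1)--(D4), so we may let $\chi$ and $\rho$ be as in Proposition~\ref{prop:scalar}.

Consider the complexified adjoint representation $\rho'\colon\pi_1(M)\to U(3)$ of $\rho$. It is trivial on $Y'$ because $\rho(\mu)$ is scalar, and it is conjugate to $\chi\oplus\chi^{-1}\oplus1$ on each lens space. Up to orientation, the boundary of $M_1\cup V\subset M$ is $L_1\sqcup L_2\sqcup L_3\sqcup Y'$. The pullback of $\hat c_2$ by $\rho'$ evaluates to zero on this boundary, so
\[
\sum_{i=1}^3\pm\langle\chi\cup\beta\chi,[L_i]\rangle=0\in\rr/\zz .
\]
The $i$th term has order dividing $a_i$, and the $a_i$ are pairwise coprime, so each term is zero. But $\chi$ is faithful on $L_2$, so the second term has order $a_2>1$. This contradiction proves the theorem.
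\end{proof}

\end{document}
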